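\documentclass[11pt]{scrartcl}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\bF}{\mathbb{F}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
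\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\adj}{adj}

\begin{document}

\title{Quasi-excellent rings have a resolution up to Frobenius after adjoining variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $R$ be a quasi-excellent ring of characteristic $p>0$, for example a Noetherian $F$-finite ring, and let $X$ be an integral projective $R$-scheme. We show that after a Nagata extension $R\to R(t_1,\dots,t_N)$ there is a projective birational model of $X$ whose perfection is the perfection of a regular scheme. There is no restriction on $p$ or on the dimension. If $R$ is an excellent local ring that is not $F$-finite, no variables are needed.

To prove this, we construct Galois alterations of varieties whose inertia is constant along the boundary strata, and we exchange this inertia for inseparability. We then pass to quasi-excellent rings by a generic perturbation of coordinates and $p$-bases.
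\end{abstract}

\tableofcontents

\section{Introduction}

Noetherian $F$-finite rings share much of the structure of algebraic varieties. They are excellent \cite{Kun76}, they are quotients of regular rings \cite{Gab04}, and by a theorem of Bhatt, Blickle, Schwede and Tucker they carry a canonical dualizing complex, which on a regular scheme is the shifted determinant of the differentials \cite{BBST26}. A basic tool that is still missing is a regular birational model. Grothendieck conjectured that one exists for every reduced quasi-excellent scheme \cite[7.9.6]{EGA}. In characteristic $p$ this is known in dimension at most three \cite{CP19}.

In this paper we prove a form of the conjecture in all dimensions, in which Frobenius is inverted and variables may be adjoined. For a finite tuple of variables $t$, let $R(t)$ be the localization of $R[t]$ at the polynomials whose coefficients generate the unit ideal, and put $X(t)=X\otimes_R R(t)$. The map $R\to R(t)$ is faithfully flat and regular, and it changes neither the dimension nor the set of maximal ideals. An \emph{inseparable alteration} is a projective surjection of integral schemes that induces a finite purely inseparable extension of function fields.

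\begin{theorem}[{\S\ref{ss:end}}]\label{main}
Let $R$ be a quasi-excellent ring of characteristic $p>0$ and $X$ an integral projective $R$-scheme. Then there are a finite tuple of variables $t$ and an inseparable alteration $Y\to X(t)$ with $Y$ regular. It factors as
\[
Y\longrightarrow X'\longrightarrow X(t),
\]
where the first map is a finite universal homeomorphism and the second is projective and birational.
\end{theorem}

In particular $X'$ and $Y$ have the same perfection. The variables serve only to supply independent differentials, and a sufficiently imperfect residue field can supply these instead. By \cite{Kun76}, the following applies to every excellent local ring of characteristic $p$ that is not $F$-finite.

\begin{corollary}\label{novariables}
Let $R$ be a quasi-excellent local ring of characteristic $p$ whose residue field $\kappa$ satisfies $[\kappa:\kappa^p]=\infty$. Then every integral projective $R$-scheme has an inseparable alteration by a regular scheme.
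\end{corollary}

For $F$-finite rings, the theorem gives a birational model on which the basic measures of $F$-singularities are nilpotent under Frobenius. Write $\omega^\bullet$ for the canonical dualizing complex of \cite{BBST26}.

\begin{corollary}\label{Ffinite}
Suppose in Theorem~\ref{main} that $R$ is $F$-finite, and call the first map $f\colon Y\to X'$. Then some iterate $F^e_*\omega^\bullet_{X'}\to\omega^\bullet_{X'}$ of the Frobenius trace factors through $f_*\bigwedge^n\Omega_Y[n]$, where $n$ is the rank of $\Omega_Y$. Moreover, in every local ring of $X'$ the tight closure of every ideal equals its Frobenius closure.
\end{corollary}

Let us compare with earlier work. De Jong constructed regular alterations of schemes of finite type over excellent schemes of dimension at most two \cite{dJ96,dJ97}, and Gabber and Temkin refined his result by controlling the degree \cite{ILO14,Tem17}. These alterations can have a nontrivial separable part. Abramovich and Oort asked whether every variety has a regular inseparable alteration \cite[2.9]{AO00}. The result closest to ours is Temkin's positive answer to this question locally along a valuation \cite{Tem13}; he proposes its extension to quasi-excellent schemes in \cite[\S1.2]{Tem13}. For general quasi-excellent schemes one has Gabber's uniformization, which is local in the $h$-topology \cite{ILO14}, and Macaulayfication \cite{Ces21}. For varieties over perfect fields of characteristic large relative to the dimension, a proof of resolution was recently sketched in \cite{PS26}; we do not use it.

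Theorem~\ref{main} does not settle Grothendieck's conjecture, nor the question of Abramovich and Oort over a perfect field, because we cannot remove the variables for $F$-finite rings. We also do not claim that $X'\to X(t)$ is an isomorphism over the regular locus.

The proof has two parts. In the first, $X$ is a variety. We refine de Jong's induction so that the inertia groups of the Galois alteration are constant along boundary strata. The idea is to mark an additive subgroup of the affine line, as in the Belyi-type arguments of \cite{Ked05}. We then degenerate the wild inertia groups to infinitesimal group schemes, which act freely on a bundle of frames, and we cut this bundle by a generic inseparable multisection. For the degeneration compare \cite{Rom12,KL13}, and for the cutting compare \cite{KV04}. The remaining tame singularities are resolved in the spirit of \cite{AdJ97}.

In the second part we remove the generic points of the image of the singular locus one at a time, following Temkin \cite{Tem08}. At each step we pull back an alteration of a finite type ambient space along a generic perturbation of an embedding. Away from the chosen prime the pullback preserves regularity, as in Kleiman's transversality theorem \cite{Kle74}. At the prime it creates regularity, by a Jacobian computation modeled on Elkik's \cite{Elk73}. The perturbation has to move a $p$-basis of the residue field as well as the coordinates.

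\subsection*{Outline of the paper}
\begin{itemize}
\item Section~\ref{s:prelim} fixes notation and states the results that we quote.
\item Section~\ref{s:var} proves Theorem~\ref{main} when $R$ is a field.
\item Section~\ref{s:pert} gives the regularity criterion for generic perturbations.
\item Section~\ref{s:proof} proves Theorem~\ref{main} and its corollaries.
\end{itemize}

\section{Preliminaries}\label{s:prelim}

All rings contain $\bF_p$, and $q$ always denotes a power of $p$. A variety is an integral separated scheme of finite type over a field. A morphism is \emph{regular} if it is flat with geometrically regular fibers. Closures of subschemes are schematic closures, so they commute with flat base change.

\subsection{Nagata extensions and generic pullbacks}

The ring $R(t)$ is functorial in $R$, its formation commutes with finite base change, and $R(t)(u)=R(t,u)$. It is quasi-excellent, or $F$-finite, if $R$ is. If $R$ is Noetherian, then so is the analogous ring $R(t_1,t_2,\dots)$ in infinitely many variables \cite{GH79}.

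Let $P\to S$ be a ring map and $\phi\colon X'\to M$ a compatible morphism from an $S$-scheme to a $P$-scheme. For a morphism $Y\to M(u)$, where the tuple $u$ may be empty, put
\[
\phi^*Y=X'(u)\times_{M(u)}Y .
\]
This is a localization of $X'\times_M Y$.

\begin{lemma}[Generic pullbacks]\label{pullback}
Suppose that $M$ is essentially of finite type over a perfect field $k$ and that $Y\to M(u)$ is an inseparable alteration with $Y$ regular. Let $X'\to X$ be a morphism of integral Noetherian $k$-schemes such that $X'\to X\times_k M$ is regular. Then $\phi^*Y\to X$ is regular, and $\phi^*Y\to X'(u)$ is an inseparable alteration.
\end{lemma}
\begin{proof}
Both maps $\phi^*Y\to X\times_kY\to X$ are regular. Hence $\phi^*Y$ is regular over $X$, and in particular reduced. It is flat over $Y$, so its generic points lie over the generic point of $M(u)$. Over that point the projection to $X'(u)$ is a finite universal homeomorphism.
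\end{proof}

\subsection{Results from the literature}

\begin{theorem}[{Semistable models, \cite[Theorem 2.4]{dJ97}, \cite[Theorem 1.5]{Tem10}}]\label{curves}
Let $X\to S$ be a morphism of projective varieties whose generic fiber $C_\eta$ is a smooth geometrically connected curve, and let $\Sigma$ be a finite set of rational points of $C_\eta$. After base change by a projective alteration of $S$, the curve $C_\eta$ has a projective semistable model that maps to $X$ and on which $\Sigma$ extends to disjoint sections of the smooth locus.
\end{theorem}

\begin{theorem}[{Tame quotients, \cite[Theorem E]{BR19}, see also \cite{Ber17}}]\label{tame}
A variety over a perfect field which is \'etale locally the quotient of a smooth scheme by a finite linearly reductive group scheme has a projective resolution of singularities.
\end{theorem}

\begin{theorem}[{Perfect descent, \cite[Theorem 4.1]{BS17}}]\label{descent}
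Functions and vector bundles on perfect schemes satisfy descent for the $v$-topology. In particular they descend along perfections of finite surjections.
\end{theorem}

Finally we need the Jacobian criterion. Let $\partial_1,\dots,\partial_m$ be derivations of the structure sheaf of a scheme $M$. We say that they \emph{control} a closed subscheme $X\subset M$ at a point $x\in X$ if the ideal of $X$ at $x$ has generators $F_1,\dots,F_c$ such that $(\partial_iF_j)$ has rank $c$ at $x$.

\begin{lemma}[Nagata's Jacobian criterion]\label{jacobian}
Let $\kappa$ be a field with $p$-basis $(b_\lambda)$, let $P=\kappa[[x_0,\dots,x_s]]$, and let $y_0,\dots,y_r$ be the coordinates of $\bP^r_P$. Let $U$ be a regular open subscheme of a closed subscheme $X\subset\bP^r_P$. Then $X$ is controlled at all points of $U$ by the $\partial/\partial x_i$, the $y_i\,\partial/\partial y_j$, and finitely many $\partial/\partial b_\lambda$.
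\end{lemma}
\begin{proof}
For a prime $\fq$ of $\kappa[[x,y]]$, the Jacobian matrix of $\fq$ with respect to the $x_i$, $y_j$ and $b_\lambda$ has rank $\operatorname{ht}\fq$ modulo $\fq$; see \cite{Nag57} or \cite[Theorem 30.10]{Mat86}. The same holds for a homogeneous prime of $P[y]$, because its extension to $\kappa[[x,y]]$ is radical of the same height. So these derivations control $X$ at each point of $U$. Finitely many suffice, as $U$ is quasi-compact.
\end{proof}

\section{Inseparable alterations of varieties}\label{s:var}

In this section $k$ is a perfect field. We first arrange the inertia of a Galois alteration, and then remove it at the cost of adjoining variables.

\subsection{Galois alterations with stratified inertia}

Let a finite group $G$ act faithfully on a toroidal variety $(Y,D)$. Strata are taken to be connected and locally closed. We call $D$ \emph{$G$-strict} if distinct components in the same orbit are disjoint.

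\begin{definition}[Stratified actions]
The action is \emph{stratified} if every $\sigma\in G$ that fixes a geometric point $y$ fixes the stratum of $y$ pointwise and preserves each branch of $D$ at $y$.
\end{definition}

This property passes to subgroups. It also passes to equivariant toroidal modifications. Indeed, a new stratum is \'etale locally a torus torsor over an old one. An element $\sigma$ as above multiplies each monomial by a unit, whose restriction to the old stratum is a root of unity. So $\sigma$ acts on the torsor by a locally constant translation, which is trivial if it has a fixed point.

\begin{proposition}\label{stratified}
Let $X$ be a projective variety whose function field is finite over $K=k(x_1,\dots,x_n)$, where the $x_i$ are variables, and let $Z\subsetneq X$ be closed. There are a finite normal extension $L/K$ containing $k(X)$, a smooth projective model $Y\to X$ of $L$ on which $G=\Aut(L/K)$ acts, and a $G$-strict simple normal crossings divisor containing the preimage of $Z$ for which the action is stratified.
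\end{proposition}
\begin{proof}
We use induction on $n$, the case $n=0$ being clear. We may assume that $k(X)/K$ is normal. Put $K_0=k(x_1,\dots,x_{n-1})$. For all sufficiently large finite normal extensions $L_0/K_0$, the field $L=k(X)L_0$ is the function field of a smooth projective geometrically connected curve $C_\eta$ over $L_0$, and $L$ is Galois over $L_0(z)$ for some $z=x_n^{1/q}$. Let $\Delta$ be the Galois group. The group $G$ fixes $z$ and is an extension of $\Aut(L_0/K_0)$ by $\Delta$. Below we enlarge $L_0$, and alter its projective model $S$, without changing notation.

\emph{Step 1: the markings.} By Theorem~\ref{curves} there is a semistable model $C_1\to S$ mapping to $X$ on which the poles of $z$ are disjoint sections of the smooth locus. By Noetherian induction on $S$, we can choose finitely many effective Cartier divisors on $C_1$ with the following property. Every component of every geometric fiber has three smooth points, none of them a pole, each lying on one of the divisors that is flat over $S$ at that point. Call these points \emph{distinguished}.

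Let $\Sigma\subset C_\eta$ consist of the generic fibers of these divisors, the preimage of $Z$, and the ramification points of $z$. Let $W$ be the $\bF_p$-span of the conjugates over $K_0$ of the finite values of $z$ on $\Sigma$. We mark the $G$-stable finite set
\[
z^{-1}(W\cup\{\infty\}),
\]
which we may assume to consist of rational points. By flatness, each distinguished point is the specialization of a marking.

Apply Theorem~\ref{curves} again to get a semistable marked model $C_2\to C_1$, and let $C$ be its stabilization. A fiber component of $C_2$ that is not contracted in $C_1$ has three points leading to markings, so it is not contracted in $C$. Hence $C_2\to C_1$ factors through $C$.

By induction we may assume that $S$ is smooth, with a stratified action of $\Aut(L_0/K_0)$, and that over the complement of its boundary the curve $C$ is smooth and the preimage of $Z$ lies in the markings. Then $G$ acts on $C$, by uniqueness of the stable model. The markings and the preimage of the boundary of $S$ make $C$ toroidal. Fix a geometric point $s$ of $S$, and call a point of $C_s$ \emph{special} if it is a node or a marking.

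\emph{Step 2: fixed points of $\Delta$.} If $\delta\in\Delta$ fixes a non-special point $c\in C_s$, then it is the identity on the component through $c$. Otherwise, for a relative coordinate $w$, the fixed scheme $\delta w=w$ would be flat over $S$ at $c$. Then $c$ would be the specialization of a ramification point, and hence marked.

Next, no $\delta\in\Delta$ interchanges the branches of a node $xy=a$. To see this, pull back to a complete discrete valuation ring that is centered at $s$ and dominates $S$. On the open annulus $|a|<|x|<1$ the function $\delta(x)/x$ would have absolute value $|a|/|x|^2$. So $\delta(x)/x-1$ would have a zero, and a marking would specialize to the node.

Over this valuation ring the quotient by $\Delta$ is therefore a semistable model of the $z$-line, in which smooth points map to smooth points and nodes map to nodes \cite[Proposition 10.3.48]{Liu02}. The curve $\bar C=C_s/\Delta$ maps to its geometric special fiber by a universal homeomorphism. So $\bar C$ is a tree of projective lines, marked by $W\cup\{\infty\}$. (If $s$ lies over the generic point, this is clear.)

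\emph{Step 3: counting directions.} For a component $E$ of $\bar C$, let $\infty_E\in E$ be the point leading to the marking $\infty$. Let $W_E\subset E\smallsetminus\{\infty_E\}$ be the set of points leading to markings in $W$. We claim that the cardinality of $W_E$ is a power of $p$. The component $E$ corresponds to a closed disc in the $z$-line, and $W_E$ is the set of its residue discs that meet the additive group $W$. So $W_E$ is empty or a torsor under a subquotient of $W$.

Suppose that $W_E$ is empty. Then $\bar C$ has an unmarked end component. Let $\tilde E\subset C_s$ be a component above it. Then $\tilde E$ has no markings. Lifting the path to $\infty$ in $\bar C$ shows that every node of $\tilde E$ leads to a pole of $z$ along a path that does not return to $\tilde E$.

The map $C_s\to C_{1,s}$ contracts trees of projective lines. Such a tree either is attached at one point and contains at most one pole, or is attached at two points and contains no pole. If $\tilde E$ is contracted, it has at least three nodes by stability, and one of them leads into a subtree without poles or points of attachment. If $\tilde E$ is not contracted, then a tree without poles is attached to it over each distinguished point. Both cases are impossible, which proves the claim.

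\emph{Step 4: the action on $C$ is stratified.} Let $\sigma\in G$ fix $c\in C_s$. Then $\sigma$ fixes the stratum $T$ of $s$ pointwise and preserves the boundary branches at $s$. It acts on the tree $\bar C$ and fixes $\infty$. So it interchanges the branches of no node of $\bar C$, and hence of no node of $C_s$. Thus it preserves the boundary branches at $c$. If $c$ is special, its stratum is \'etale over $T$ and is therefore fixed pointwise.

Let $c$ be non-special, and let $E$ be the component containing its image $\bar c$. Then $\sigma$ acts on $E\smallsetminus\{\infty_E\}\cong\bA^1$ as a homothety with center $\bar c\notin W_E$. The order of this homothety is prime to $p$ and divides the cardinality of $W_E$. So it is trivial by Step 3. Hence $\sigma$ agrees with an element of $\Delta$ on the component through $c$, and it is the identity there by Step 2. The normalization of $C_T$ is a family of smooth stable pointed curves, and these have no infinitesimal automorphisms. So $\sigma$ fixes the whole stratum of $c$.

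Finally take an equivariant projective toroidal resolution $Y\to C$ with $G$-strict boundary; see \cite{KKMS} or \cite[Expos\'e VIII]{ILO14}.
\end{proof}

\subsection{Exchanging inertia for inseparability}

Fix a smooth projective variety $Y$ with a stratified action of $G$ and a $G$-strict simple normal crossings boundary. We shall construct a vector bundle on a stacky modification of $Y/G$. Local descriptions are given over $\bar k$, at closed points.

\begin{lemma}[Generation by divisorial inertia]\label{reflections}
There is a smooth proper Deligne--Mumford stack $\cY_0$ over $[Y/G]$, with simple normal crossings boundary, whose coarse space is projective and birational over $Y/G$, and which has the following form \'etale locally at each point of the coarse space. It is $[U/\Gamma]$, where $U$ is smooth and affine, and $\Gamma$ fixes a point $y\in U$ and preserves the boundary branches $x_1=0,\dots,x_r=0$ through $y$. Writing $\chi_i(\sigma)=(\sigma x_i/x_i)(y)$, we have:
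\begin{enumerate}
\item the common kernel $\Pi$ of the $\chi_i$ is a $p$-group;
\item $\Gamma$ is generated by the pointwise stabilizers $G_i$ of the divisors $x_i=0$;
\item the kernel of $\Gamma\to G$ has order prime to $p$.
\end{enumerate}
\end{lemma}
\begin{proof}
Define the characters $\chi_i$ in the same way on the stabilizer of a point $y\in Y$. Let $J$ be a set of branches at $y$. An element of order prime to $p$ with $\chi_j=1$ for all $j\notin J$ acts trivially on the tangent space of the intersection of the branches in $J$, so it fixes that intersection. For $J=\emptyset$ this shows that the common kernel $\Pi_y$ is a $p$-group.

Let $N=\bZ^r$ be the lattice of the cone of $y$, and let $N'\supset N$ be dual to the lattice of monomials with trivial character. The index is prime to $p$. By the previous paragraph the lattices $N'$ are compatible with faces, so they form a $G$-invariant integral structure on the cone complex. By \cite{KKMS}, applied to the quotient complex, there is a $G$-invariant projective subdivision that refines the barycentric subdivision and is regular for $N'$. Let $Y_0\to Y$ be the corresponding modification.

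Consider a point of $Y_0$ above $y$, with cone $\tau$. Let $e_i'$ be the primitive generators of $\tau$ in $N'$, and $e_i=m_ie_i'$ those in $N$. The lattice $\bigoplus\bZ e_i$ defines a smooth local cover $U$ of $Y_0$, which has degree prime to $p$ and is \'etale in codimension one. These covers are the charts of the canonical stack of $Y_0$ \cite[Proposition 2.8]{Vis89}. Let $\cY_0$ be the quotient of this stack by $G$.

The local group $\Gamma$ is an extension of $\bigoplus\bZ e_i'/\bZ e_i\cong\prod\mu_{m_i}$ by $\Pi_y$, which gives (1) and (3). The same computation for the ray $e_i$ shows that $G_i$ maps onto $\mu_{m_i}$. Since $\tau$ lies in a barycentric cone and meets the interior of the cone of $y$, one of its rays lies in that interior. The corresponding divisor is fixed by $\Pi_y$. This gives (2).
\end{proof}

Each $G_i$ is normal in $\Gamma$. Put $\Pi_i=G_i\cap\Pi$. The character $\chi_i$ identifies $G_i/\Pi_i$ with $\mu_{m_i}$, and the other $\chi_j$ are trivial on $G_i$.

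\begin{construction}[A vector bundle with trivial inertia action]\label{bundle}
Let $q$ be congruent to $1$ modulo all $m_i$ that occur. Let $\cY_q\to\cY_0$ be the $q$-th root stack along all boundary components. Over a chart it is $[\tilde U/\Gamma\times\bG_m^r]$, where
\[
\tilde U=\{x_i=\lambda_iz_i^q\}\subset U\times\bG_m^r\times\bA^r,\qquad
\sigma z_i=\chi_i(\sigma)z_i,\qquad
\sigma\lambda_i=\lambda_i\,\frac{\sigma x_i}{\chi_i(\sigma)x_i}.
\]
The map $z\colon\tilde U\to\bA^r$ is smooth, and the point $(y,1,0)$ has stabilizer $\Gamma\times\mu_q^r$. For $\sigma\in\Pi_i$ we have $\sigma x_j/x_j\equiv1$ modulo $x_i$ for all $j$. Therefore
\begin{equation}\label{deep}
\Pi_i\text{ acts trivially on }\tilde U\text{ modulo }z_i^q .
\end{equation}

Let $V=\bar k[G]$ be the regular representation. Filter it by $V_0=0$ and $V_{j+1}/V_j=(V/V_j)^{\Pi_i}$. For $n=jm_i+a$ with $0\le a<m_i$, let $F^i_n\subset V_{j+1}$ be the preimage of the sum of the eigenspaces of $G_i$ on $V_{j+1}/V_j$ for the characters $1,\chi_i^{-1},\dots,\chi_i^{-a}$. This is an increasing exhaustive $\Gamma$-stable filtration. It satisfies $F^i_0=V^{G_i}$, and $G_i$ acts on $F^i_n/F^i_{n-1}$ through $\chi_i^{-n}$.

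The regular representation defines a vector bundle on $\cY_q$. Let $\Lambda$ be the reflexive subsheaf that agrees with it away from the boundary and is generated by $\sum_n z_i^nF^i_n$ at the generic point of $z_i=0$. This prescription is canonical, so it defines $\Lambda$ globally and over $k$. On $\tilde U$ it is the pullback of the $\bar k[z]$-module
\[
\Lambda_\Gamma=\bigoplus_{n\in\mathbb N^r}z^n\,(F^1_{n_1}\cap\dots\cap F^r_{n_r}),
\]
which does not depend on $q$. For $\sigma\in G_i$ we have $(\sigma-1)\Lambda_\Gamma\subset z_i\Lambda_\Gamma$. So Lemma~\ref{reflections}(2) gives
\begin{equation}\label{trivial}
\Gamma\text{ acts trivially on }\Lambda_\Gamma/(z)\Lambda_\Gamma .
\end{equation}

By toric flattening there is a smooth projective toric modification $B\to\bA^r$ with two properties. First, the sheaf $E=\cO_B\cdot\Lambda_\Gamma\subset\cO_B\otimes V$ is locally free. Second, the subalgebra of $\Fun(\Pi,\cO_B)$ generated by the matrix coefficients of $E$ is locally free. The spectrum $\cP$ of this algebra is the closure of $\Pi$ in $GL(E)$. It is thus a finite flat subgroup scheme, and it equals $\Pi$ over the torus.

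Both properties persist under further toric modifications, and only finitely many local data occur. So we may obtain all the $B$ from a single toric modification of $\bA^I$, where $I$ is the set of boundary components. Let $\cY\to\cY_q$ be its pullback along $\cY_q\to[\bA^I/\bG_m^I]$, and let $\cE$ be the vector bundle on $\cY$ generated by $\Lambda$. The coarse space $\pi\colon\cY\to Q$ is projective and birational over $Y/G$.

It remains to fix $q$. We take it so large that $\fm_v^q\Fun(\Pi,\cO_{B,v})\subset\cO(\cP)_v$ for every chart and every generic point $v$ of a toric divisor of $B$.
\end{construction}

For a vector bundle $\cF$, let $\St_N(\cF)$ be the space of surjections $\cO^N\to\cF$.

\begin{lemma}\label{stiefel}
The coarse space of $\St_N(\cE)$ is \'etale locally the quotient of a smooth scheme by a finite diagonalizable group scheme.
\end{lemma}
\begin{proof}
Put $U'=\tilde U\times_{\bA^r}B$, which is smooth and affine over $B$. We claim that the action of $\Pi$ on $U'$ extends to $\cP$. This means that for each function $f$ the map $\sigma\mapsto\sigma f$ lies in $\cO_{U'}\otimes\cO(\cP)$. As this sheaf is locally free, it suffices to check the condition over the generic point $v$ of each toric divisor.

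Let $\Pi_v$ be the kernel of the action of $\Pi$ on $E\otimes k(v)$. Then $\cO(\cP)_v$ contains the characteristic functions of the cosets of $\Pi_v$. By the choice of $q$, it is enough to show that $\Pi_v$ acts trivially on $U'$ modulo $\fm_v^q$.

Let $G_J$ and $\Pi_J$ be the groups generated by the $G_i$ and by the $\Pi_i$ with $z_i\in\fm_v$. We have $V^{G_J}\subset E_v\subset\cO_{B,v}\otimes V$, so $V^{G_J}$ injects into $E\otimes k(v)$. Thus $\Pi_v$ acts trivially on $V^{G_J}$, and therefore lies in $G_J\cdot\ker(\Gamma\to G)$. Modulo $\Pi_J$ the latter group is generated by normal subgroups of order prime to $p$. Hence $\Pi_v\subset\Pi_J$, and the claim follows from \eqref{deep}.

Since $GL(E)$ acts freely on $\St_N(E)$, the group scheme $\cP$ acts freely on the smooth scheme $U'\times_B\St_N(E)$. The quotient is therefore smooth. It is also the quotient by $\Pi$, since invariance can be tested over the torus. The coarse space in question is \'etale locally the further quotient by the diagonalizable group $\Gamma/\Pi\times\bG_m^r$, which acts properly. We conclude by the local structure of tame stacks \cite[Theorem 3.2]{AOV08}.
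\end{proof}

\begin{lemma}\label{frobdescent}
There are an integer $e$ and a vector bundle $\cF$ on $Q$ such that $F^{e*}\cE\cong\pi^*\cF$.
\end{lemma}
\begin{proof}
The group of $\bar k$-points of any stabilizer of $\cY$ is a subgroup of some $\Gamma$, and the corresponding fiber of $\cE$ is a quotient of $\Lambda_\Gamma/(z)\Lambda_\Gamma$. By \eqref{trivial} the action on this fiber is trivial.

Choose a finite surjection $Z\to\cY$ from a scheme \cite[Theorem 2.7]{EHKV01}. The map $Z\times_\cY Z\to Z\times_QZ$ is finite and surjective, and the descent isomorphism of $\cE|_Z$ takes equal values at $\bar k$-points with equal images. By Theorem~\ref{descent} it is defined on the perfection of $Z\times_QZ$, and it yields a vector bundle on $Q_{\mathrm{perf}}$. By the same theorem, the pullback of this bundle to any perfect scheme over $\cY$ is canonically the pullback of $\cE$. Apply this to the perfection of a smooth groupoid presenting $\cY$, and descend to a finite Frobenius level.
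\end{proof}

\begin{theorem}[The case of varieties]\label{varieties}
Let $X$ be a quasi-projective variety over a field $\kappa$. There are a finite purely inseparable extension $\kappa'/\kappa$, a tuple of variables $u$, and an inseparable alteration of $(X_{\kappa'(u)})_{\mathrm{red}}$ that is geometrically regular over $\kappa'$. The field $\kappa'$ may be replaced by any larger finite purely inseparable extension.
\end{theorem}
\begin{proof}
By descent from the perfect closure we may assume that $\kappa=k$ is perfect. We may also assume that $X$ is projective. Apply Proposition~\ref{stratified} and replace $G$ by its subgroup $\Aut(L/k(X))$. Then $Y/G\to X$ is an inseparable alteration, so it suffices to treat the variety $Q$ of Construction~\ref{bundle}.

Twist $\cE$ by an ample line bundle from $Q$ so that $\cF$ is globally generated. This does not affect Lemma~\ref{stiefel}, which is local on $Q$. Take $N\ge\dim Q+\operatorname{rk}\cF$. Relative Frobenius gives a proper map
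\[
\St_N(\cE)\longrightarrow\St_N(F^{e*}\cE)\longrightarrow\St_N(\cF),
\]
which is bijective on isomorphism classes of geometric points. So the coarse space of the source is an inseparable alteration of $\St_N(\cF)$. By Lemma~\ref{stiefel} and Theorem~\ref{tame}, we obtain a smooth inseparable alteration of $\St_N(\cF)$.

Let $\bA$ be the affine space $H^0(Q,\cF)^N$, with function field $k(u)$. The evaluation map from $Q\times\bA$ to the total space of $\cF^{\oplus N}$ is smooth. The complement of $\St_N(\cF)$ has codimension $N-\operatorname{rk}\cF+1>\dim Q$, so its preimage does not dominate $\bA$. We thus have a regular morphism $Q_{k(u)}\to\St_N(\cF)$. Pull back the smooth alteration along it, and apply Lemma~\ref{pullback} over $\Spec k$.
\end{proof}

\section{Generic perturbations}\label{s:pert}

In this section we show that a small generic displacement of a subscheme is transversal to every regular scheme over a suitable blow-up, provided that the regular scheme does not depend on the displacement to first order.

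\subsection{A criterion for regularity}

Let $P$ be a Noetherian domain, $\fn\subset P$ a nonzero ideal, and $M=\bP^r_P$. Let $X\subset M$ be a closed subscheme that is controlled outside $V(\fn)$ by derivations $\partial_1,\dots,\partial_m$ of $\cO_M$.

\begin{proposition}\label{criterion}
There are an integer $e\ge3$ and an ideal $\fa\subset\cO_M$ containing a power of $\fn$, with blow-up $\tilde M\to M$, such that the following holds. Let $\epsilon_j$ be generators of $\fn^e$. Let $Y$ be a regular Noetherian $\tilde M$-scheme with functions $t_{ij}$, and let $h\colon Y\to M$ be a morphism that agrees with the structure morphism over $V(\fn)$. Assume:
\begin{enumerate}
\item $h^*F\equiv F-\sum_{i,j}t_{ij}\epsilon_j\partial_iF$ modulo $\fn^{2e-1}\cO_Y$, for all local sections $F$ of $\cO_M$;
\item there are derivations $D_{ij}$ of $\cO_Y/\fn^2\cO_Y$ that kill $\cO_{\tilde M}$ and are dual to the $t_{ij}$.
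\end{enumerate}
Then the closure $Z$ of $h^{-1}(X)\smallsetminus V(\fn)$ in $Y$ is regular at all points over $V(\fn)$.
\end{proposition}
\begin{proof}
Let $I$ be the ideal of $X$. On each standard affine chart of $M$ there are finitely many pairs $(F,\eta)$, consisting of a column $F=(F_1,\dots,F_c)$ of elements of $I$ and a function $\eta$ with $\eta I\subset(F)$, such that
\[
\fn^a\subset I+\sum_{(F,\eta)}\eta J_F
\]
for some $a\ge1$. Here $J_F$ is the ideal of $c\times c$ minors of the matrix with columns $\partial_iF$. Use the same $a$ on all charts and put $e=a+3$. On each chart consider the ideals
\[
\fn,\qquad I+\fn^e,\qquad(\eta)+\fn^a,\qquad J_F+\fn^a,\qquad(\adj(A)F)+\det(A)\fn^e+\fn^{a+e},
\]
where $A$ runs over the $c\times c$ submatrices. Extend each to an ideal on $M$ containing a power of $\fn$, and let $\fa$ be their product.

Let $y\in Z$ lie over $V(\fn)$, and let $O$ be the local ring of $\tilde M$ at its image. The listed ideals for a chart below $y$ are principal in $O$. Write $\fn O=\nu O$, and renumber so that $\epsilon_1$ generates $\nu^eO$. Choose a valuation $v$ centered at $y$ on the function field of a component of $Z$, so that $0<v(\nu)<\infty$. Each listed ideal is generated in $O$ by any of its elements of minimal value.

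By (1), elements of $I$ have value at least $e\,v(\nu)$. So some pair $(F,\eta)$ satisfies $v(\eta J_F)\le a\,v(\nu)$. It follows that $\eta$ divides $\nu^a$ in $O$, and that some minor $\det A$ divides $\nu^a$ and all other minors. Renumber so that $A$ has columns $\partial_1F,\dots,\partial_cF$. By (1), $h^*\eta$ is a unit multiple of $\eta$. So $h^*F$ defines $h^{-1}(X)$ in $\Spec\cO_{Y,y}[1/\nu]$, and so does the column
\[
H=-\epsilon_1^{-1}A^{-1}h^*F=b+\sum_{i,j}t_{ij}\,\frac{\epsilon_j}{\epsilon_1}\,A^{-1}\partial_iF+\rho,
\qquad b=-\epsilon_1^{-1}A^{-1}F .
\]
The entries of $\rho$ lie in $\nu^{e-1-a}\cO_{Y,y}=\nu^2\cO_{Y,y}$. By Cramer's rule the columns $A^{-1}\partial_iF$ lie in $O^c$, and the first $c$ of them form the standard basis. Since $H$ vanishes on the chosen component of $Z$, we get $v(b)\ge0$. So the last listed ideal is generated by $\epsilon_1\det A$, which means that $b\in O^c$.

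Thus $H_1,\dots,H_c$ lie in $\fm_y$, and $D_{i1}H_{i'}=\delta_{ii'}$ for $i,i'\le c$ by (2). As $\nu^2\in\fm_y^2$, the $H_i$ are linearly independent in $\fm_y/\fm_y^2$. So $\cO_{Y,y}/(H)$ is a regular local domain in which $\nu\ne0$. It agrees with $h^{-1}(X)$ after inverting $\nu$, and hence it equals $\cO_{Z,y}$.
\end{proof}

In both applications, condition (1) arises as follows. We have an automorphism $\Phi$ of a base change of $M$, congruent to the identity modulo $\fn^e$, with
\begin{equation}\label{taylor}
\Phi^*F\equiv F+\sum_{i,j}t_{ij}\epsilon_j\partial_iF\pmod{\fn^{2e}} .
\end{equation}
Since $\Phi^*-1$ maps $\fn^e$ into $\fn^{2e-1}$, the inverse $\Phi^{-1}$ satisfies the congruence in (1).

\subsection{Alterations that are regular over an open set}

Our first application strengthens Theorem~\ref{varieties} over $\bF_p$.

\begin{proposition}\label{flexible}
Let $P=\bF_p[x_1,\dots,x_s]$, let $\delta\in P$, and let $V$ be an integral projective $P$-scheme such that $V[1/\delta]$ is nonempty and regular. There is an inseparable alteration $Y\to V(u')$, for some tuple $u'$, such that $Y$ is a regular scheme and $Y[1/\delta]\to V[1/\delta]$ is a regular morphism.
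\end{proposition}
\begin{proof}
Embed $V$ in $M=\bP^r_P$ and put $\fn=(\delta)$. The derivations $\partial/\partial x_i$ and $y_i\,\partial/\partial y_j$ control $V$ outside $V(\fn)$. Let $e$ and $\tilde M$ be given by Proposition~\ref{criterion}. By Theorem~\ref{varieties} and localization, there is an inseparable alteration $Y_0\to\tilde M(u)$ with $Y_0$ regular.

Let $t$ consist of variables $t_1,\dots,t_s$ and the entries of a square matrix $T$ of size $r+1$. The formulas
\[
x_i\longmapsto x_i+\delta^et_i,\qquad y\longmapsto(1+\delta^eT)y
\]
define a morphism $\phi\colon V(t)\to M$. After inverting $\delta$, the map $V(t)\to V\times M$ is a localization of a smooth map. Let $Y$ be the closure of $(\phi^*Y_0)[1/\delta]$ in $\phi^*Y_0$. By Lemma~\ref{pullback}, it only remains to show that $Y$ is regular along $\delta=0$.

Let $P'$ be the $\delta$-adic completion of $P(t)$. The same formulas define an automorphism $\Phi$ of $\bP^r_{P'}$ satisfying \eqref{taylor}. The scheme $Y'=Y_0\otimes_PP'$ is regular, and modulo $\delta^2$ it is a localization of an affine space over $Y_0$ with coordinates $t$. So Proposition~\ref{criterion} applies to the composite
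\[
h\colon Y'\longrightarrow\bP^r_{P'}\xrightarrow{\ \Phi^{-1}\ }\bP^r_{P'}\longrightarrow M .
\]
Here $h^{-1}(V)$ is the base change to $P'$ of $V(t)\times_{\phi,M}Y_0$. Regularity along $\delta=0$ descends from the completion, which finishes the proof.
\end{proof}

\section{Inseparable alterations over quasi-excellent rings}\label{s:proof}

We now combine the two previous sections. The main step removes one generic point from the image of the singular locus without adding new points to that image.

\subsection{Removing one prime}

\begin{proposition}\label{step}
Let $R$ be a quasi-excellent domain and $X\subset\bP^r_R$ an integral closed subscheme that dominates $\Spec R$. Let $\fp\ne0$ be a prime such that $X\otimes R_\fp$ is regular outside its closed fiber. Then there is an inseparable alteration $Y\to X(\tau)$, for some tuple $\tau$, such that $Y\to X$ is a regular morphism outside $V(\fp)$ and $Y$ is regular at all points over $\fp R(\tau)$.
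\end{proposition}
\begin{proof}
\emph{Step 1: a formal embedding.} Let $A$ be the completion of $R_\fp$ and $\kappa$ its residue field. Choose elements $\beta_\lambda\in R$ whose residues $b_\lambda$ form a $p$-basis of $\kappa$. Choose generators $\xi_1,\dots,\xi_s$ of $\fp$ and put $\xi_0=0$. There is a surjection
\[
P=\kappa[[x_0,\dots,x_s]]\longrightarrow A,\qquad b_\lambda\mapsto\beta_\lambda,\quad x_i\mapsto\xi_i .
\]
It embeds $X_A$ in $M=\bP^r_P$. Put $\fn=(x_0,\dots,x_s)$. By quasi-excellence, $X_A$ is regular outside $V(\fn)$. So it is controlled there by the derivations of Lemma~\ref{jacobian}, with $\lambda$ in a finite set $J_0$. Let $e$, $\fa$ and $\tilde M$ be given by Proposition~\ref{criterion}, let $\epsilon_j$ be the monomials of degree $e$ in $x$, and choose $d$ with $\fn^d\subset\fa$.

\emph{Step 2: a model of finite type.} The ideal $\fa$ is defined over $\kappa_1[[x]]$ for a finitely generated subfield $\kappa_1\subset\kappa$. Write $\kappa_1=\kappa_0(\theta)$, where $\kappa_0$ is purely transcendental over $\bF_p$ and $\theta$ is separable algebraic over $\kappa_0$. The map
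\[
\kappa_0[w,x_1,\dots,x_s]\longrightarrow\kappa_1[[x_0,\dots,x_s]],\qquad w\mapsto\theta+x_0,
\]
is the completion at a maximal ideal. So $\fa$ is generated by an ideal $\fa_0$ on projective space over the source.

Apply Theorem~\ref{varieties} to the blow-up of $\fa_0$, taking the purely inseparable extension to be $\kappa_0^{1/q}=\bF_p(\alpha_1,\dots,\alpha_m)$, and spread out. We obtain variables $u$, a nonzero $\delta_0\in\bF_p[\alpha,u]$, and an inseparable alteration
\[
V_0\longrightarrow\bP^r_B,\qquad B=\bF_p[\alpha,u,1/\delta_0][w,x_1,\dots,x_s],
\]
such that $V_0$ is smooth over $\bF_p[\alpha]$, and such that $\fa_0$ is defined over $B$ and invertible on $V_0$.

We shall need a common denominator for $\alpha$ and $w$. So take a new variable $\gamma$ and form the polynomial ring
\[
P_0=\bF_p[u,\gamma,\gamma w,\gamma\alpha_1,\dots,\gamma\alpha_m,x_1,\dots,x_s].
\]
Then $B[\gamma^{\pm1}]=P_0[1/\delta]$, where $\delta$ is $\delta_0$ times a high power of $\gamma$. Extend $V_0\times\bG_m$ to an inseparable alteration $V\to\bP^r_{P_0}$. Let $Y_1\to V(u')$ be given by Proposition~\ref{flexible}.

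\emph{Step 3: the perturbation.} Choose a finite set $J\supset J_0$ such that $\kappa^+=\kappa(b_\lambda^{1/q}:\lambda\in J)$ contains the $\alpha_i$. Put $\ell=\max(2e,d+2)$. For an element $f$ of an $R$-algebra, let $f^\sharp$ denote $f$ plus a linear combination of all monomials of degree $\ell$ in $\xi$, whose coefficients are new variables each time.

Take variables $t$ as in Proposition~\ref{criterion}, arranging those for the derivations $y_a\,\partial/\partial y_{a'}$ into matrices $T_j$. Put
\[
\xi_i'=\xi_i+\sum_jt_{ij}\epsilon_j(\xi),\qquad
\beta'_\lambda=\beta_\lambda+\sum_jt_{\lambda j}\epsilon_j(\xi)\quad(\lambda\in J_0),\qquad
g=1+\sum_j\epsilon_j(\xi)T_j .
\]
For $\lambda\in J\smallsetminus J_0$ put $\beta'_\lambda=\beta_\lambda^\sharp$, and call the new variables $t'$. Define
\[
R_1=R(t,t'),\qquad R_2=R_1[z_\lambda:\lambda\in J]/(z_\lambda^q-\beta'_\lambda).
\]
The ideal $\fp R_2$ is prime, because the $b_\lambda$ are $p$-independent. We write $A_i$ for the complete local ring of $R_i$ at $\fp R_i$.

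The same formulas, with $x$ and $b$ in place of $\xi$ and $\beta$, define an automorphism of $P_1=\kappa(t,t')[[x]]$ that fixes $t$, $t'$ and the remaining $b_\lambda$. Together with the matrix $1+\sum\epsilon_jT_j$, it gives an automorphism $\Phi$ of $\bP^r_{P_1}$. This satisfies \eqref{taylor}, since $\Phi^*-1$ is a derivation modulo $\fn^{2e}$ and can be computed on the coordinates and the $p$-basis. Composing the automorphism with the presentation from Step 1 gives a surjection $\pi\colon P_1\to A_1$ with $x_i\mapsto\xi_i'$ and $b_\lambda\mapsto\beta'_\lambda$ for $\lambda\in J$. It extends to $\kappa^+(t,t')[[x]]\to A_2$ by $b_\lambda^{1/q}\mapsto z_\lambda$.

Choose $c\in R_2\smallsetminus\fp R_2$ and $c_0,\dots,c_m\in R_2$ with
\[
c_0/c\equiv\pi(\theta+x_0),\qquad c_i/c\equiv\pi(\alpha_i)\quad(i\geq 1)\pmod{\fp^\ell A_2}.
\]
Let $t''$ be the variables in $c^\sharp,c_0^\sharp,\dots,c_m^\sharp$. Put $R_3=R_2(t'',u)$ and $X_3=X\otimes_RR_3$. Define $P_0\to R_3$ by
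\[
u\mapsto u,\qquad\gamma\mapsto c^\sharp,\qquad\gamma w\mapsto c_0^\sharp,\qquad\gamma\alpha_i\mapsto c_i^\sharp,\qquad x_i\mapsto\xi_i' .
\]
Together with $g\in GL_{r+1}(R_3)$, this gives a morphism $\phi\colon X_3\to\bP^r_{P_0}$. Let $Y\subset\phi^*Y_1$ be the closure of the part outside $V(\fp)$.

\emph{Step 4: outside $V(\fp)$.} Invert one of $\xi_1,\dots,\xi_s$. Each perturbed element then contains a variable of its own with invertible coefficient. After a triangular change of variables, $R_3$ becomes a localization of a polynomial ring over $R$ whose variables include the $z_\lambda$, the entries of $g$, and the images of the variables of $P_0$. So $X_3\to X\times\bP^r_{P_0}$ is regular outside $V(\fp)$.

The scheme $X_3$ is finite, flat and radicial over a Nagata extension of $X$, and we have just seen that it is generically reduced. So it is integral. By Lemma~\ref{pullback}, $Y$ is an inseparable alteration of $X(\tau)$, where $\tau=(t,t',t'',u,u')$, and $Y\to X$ is regular outside $V(\fp)$.

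\emph{Step 5: over $\fp$.} The element $\delta$ maps to a unit of $A_3$, and $Y_1\to V$ is a regular morphism where $\delta$ is invertible. So it suffices to show that in $X_{A_3}\times_{\bP^r_B}V_0$ the closure of the complement of the closed fiber is regular along the closed fiber.

Put $\kappa_3=\kappa^+(t,t',t'',u)$ and $P_3=\kappa_3[[x]]$, so that $A_3=A_1\otimes_{\pi,P_1}P_3$. The embedding of $X_{A_3}$ in $\bP^r_{P_3}$ given by $\pi$ and $g$ identifies it with the preimage of $X_A$ under
\[
h\colon\bP^r_{P_3}\longrightarrow\bP^r_{P_1}\xrightarrow{\ \Phi^{-1}\ }\bP^r_{P_1}\longrightarrow M .
\]
Let $\psi_0\colon B\to P_3$ be the flat map that sends $w$ to $\theta+x_0$ and each of $\alpha_i$, $u_i$, $x_i$ to itself. By the choice of the $c_i$, the map $B\to A_3$ lifts to a map $\psi\colon B\to P_3$ with $\psi\equiv\psi_0$ modulo $\fn^\ell$. Put
\[
Y'=V_0\otimes_{B,\psi}P_3,\qquad Y_0'=V_0\otimes_{B,\psi_0}P_3 .
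\]
These schemes agree modulo $\fn^\ell$. The fiber product that we must study is the preimage of $X_A$ in $Y'$ under $h$. Condition (1) of Proposition~\ref{criterion} holds by \eqref{taylor}. It remains to check the other hypotheses for $Y'$.

First, $Y_0'$ is regular. Indeed, it is obtained from the regular scheme $V_0\otimes_{\bF_p[\alpha]}\kappa^+(t,t',t'')$ by a localization, followed by base change along the regular map $\kappa_3[w,x_1,\dots,x_s]\to P_3$.

Now each of $Y'$ and $Y_0'$ is cut out in the corresponding smooth $P_3$-scheme $V_0\otimes_{\bF_p[\alpha]}P_3$ by the equations that prescribe the values of $u,w,x_1,\dots,x_s$. For $Y_0'$ these equations form a regular sequence, since $\psi_0$ is flat. So they are part of a regular system of parameters at each point of the closed fiber. This condition depends only on the reduction modulo $\fn^2$, so it also holds for $Y'$. Being projective over $P_3$, the scheme $Y'$ is therefore regular.

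Next, since $\ell>d$, both $\psi(\fa_0)$ and $\psi_0(\fa_0)$ generate the extension of $\fa$ to $\bP^r_{P_3}$. So $\fa$ is locally principal on $Y'$. It is nonzero at each point of the closed fiber, as this holds modulo $\fn^\ell$ on $Y_0'$. Thus $Y'$ and $Y_0'$ both map to $\tilde M$. The ratios of generators of $\fa$ on the two schemes agree modulo $\fn^{\ell-d}$, so the two maps agree modulo $\fn^2$.

Finally, modulo $\fn^2$ the scheme $Y_0'$, with its map to $\tilde M$, is obtained by base change from $\kappa^+(u)$ to $\kappa_3$. The partial derivatives with respect to the variables $t$ therefore give the derivations in condition (2). Proposition~\ref{criterion} now finishes the proof.
\end{proof}

\subsection{Proof of the main results}\label{ss:end}

\begin{proof}[Proof of Theorem~\ref{main}]
Replacing $R$ by a quotient, we may assume that it is a domain dominated by $X$. For an inseparable alteration $Y\to X(t_1,\dots,t_N)$, the image of the singular locus of $Y$ in $\Spec R(t_1,\dots,t_N)$ is closed, by quasi-excellence and properness. Let $B(Y)$ be its preimage in the Noetherian space $\Spec R(t_1,t_2,\dots)$. Choose $N$ and $Y$ with $B(Y)$ minimal.

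Suppose that $Y$ is not regular, and let $\fp$ be a generic point of the image of its singular locus. If $\fp\ne0$, apply Proposition~\ref{step} to $Y$. If $\fp=0$, apply Theorem~\ref{varieties} to the generic fiber of $Y$ and take a projective closure. In both cases we obtain an inseparable alteration $Y'$ of a Nagata extension of $Y$ with $B(Y')\subset B(Y)$, and the extension of $\fp$ is not in $B(Y')$. This contradicts minimality, so $Y$ is regular.

For the factorization, choose $q$ such that the $q$-th powers of rational functions on $Y$ lie in the function field of $X(t)$. Let $X'$ be the schematic image of the $q$-power relative Frobenius of $Y$ over $X(t)$. It has the same underlying space as $Y$, and its structure sheaf is $\cO_{X(t)}\cdot\cO_Y^q$. So it is projective and birational over $X(t)$, and $Y\to X'$ is a finite universal homeomorphism.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{novariables}]
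Let $X$ be an integral projective $R$-scheme with function field $K$, and let $\fm$ be the maximal ideal of $R$. The alteration of Theorem~\ref{main} spreads out to a projective morphism $\mathcal Z\to X\otimes R[t,1/f]$, where $f\in R[t_1,\dots,t_N]$ is nonzero modulo $\fm$. After changing $f$ we may assume that $\mathcal Z$ is regular. There is a nonzero $f_1\in K[t]$ such that this morphism is a finite universal homeomorphism over $\Spec K[t,1/ff_1]$.

Choose a coefficient field $\kappa\subset R/\fm^2$ and a $p$-basis of $\kappa$. The finite type $\kappa$-scheme $\mathcal Z\otimes R/\fm^2$, together with the functions $t_i$, is defined over the subfield generated by $\kappa^p$ and finitely many elements of the $p$-basis. Let $b_1,\dots,b_N$ be further elements of the $p$-basis. Then the $\partial/\partial b_i$ extend to derivations of $\cO_{\mathcal Z}/\fm^2$ that kill $t$.

Let $c_i\in R$ lift $b_i+d_i^p\in\kappa\subset R/\fm^2$. Letting the $d_i$ range over large finite subsets of $\kappa$, we can arrange that $f(c)$ is a unit and $f_1(c)\ne0$. The derivations show that the $t_i-c_i$ are part of a regular system of parameters at each of their common zeros over $\fm$. So the fiber $\mathcal Z_c$, which is projective over $R$, is regular. It has exactly one point over the generic point of $X$, and the residue field there is finite and purely inseparable over $K$. The connected component of this point is the required alteration.
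\end{proof}

\begin{proof}[Proof of Corollary~\ref{Ffinite}]
We have $\cO_Y^q\subset\cO_{X'}\subset\cO_Y$ for some $q=p^e$. So $F^e\colon X'\to X'$ factors through $f$, and the trace of $F^e$ factors through $f_*f^!\omega^\bullet_{X'}$. By the main theorem of \cite{BBST26}, we have $f^!\omega^\bullet_{X'}\cong\omega_Y^\bullet\cong\bigwedge^n\Omega_Y[n]$.

Let $I$ be an ideal of a local ring of $X'$, and let $S$ be the corresponding regular local ring of $Y$. If $x$ lies in the tight closure of $I$, then $x\in IS$, since ideals of $S$ are tightly closed. Hence $x^q\in I^{[q]}$, so $x$ lies in the Frobenius closure of $I$. The opposite inclusion always holds.
\end{proof}

\end{document}
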